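\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{open}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Branch sets of two-valued objects]{Branch sets of two-valued objects:\\
flexibility of harmonic functions\\ and of stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which submanifolds occur as branch sets of stable minimal
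hypersurfaces in Euclidean space.

We prove that every closed orientable submanifold of codimension two in a ball
of $\R^n$, $n\ge3$, becomes, after an arbitrarily small smooth perturbation, the
branch set of a stable two-valued minimal graph over the whole ball. In
particular, branch sets can be compact, and every knot and link occurs when
$n=3$. Without orientability, there is exactly one topological obstruction to
nondegenerate branching.

These branch sets survive every small perturbation of the boundary values. The
method also gives entire two-valued harmonic functions of polynomial growth with
the same branch sets, again up to a small perturbation.

The proof adapts a principle found by Dipierro, Savin and Valdinoci for
fractional problems: the coefficient of the leading singular term can be
prescribed almost freely for the linear equation, while the nonlinear equation
requires it to vanish.
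\end{abstract}

\maketitle

\section{Introduction}

\subsection{Branching of two-valued objects}

A stable minimal hypersurface that is only immersed may have branch points. Near
the simplest ones it is the graph of a two-valued function, whose sheets are
exchanged by a turn around a set of codimension two and merge tangentially along
that set. The model is $\pm\Re(x_1+ix_2)^{3/2}$.

Regularity theory puts strong upper bounds on the branch set. This article deals
with the converse problem: \emph{which sets occur}? In particular, when the
hypersurface has dimension at least three, can the branch set be compact, can it
be knotted, and can it resist perturbations of the boundary?

The difficulty is visible in the linear equation. A two-valued harmonic function
that branches along a given submanifold grows, as a rule, like the square root
of the distance from it. A graph with bounded slope cannot contain such a term.
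Its coefficient has to vanish at every point of the submanifold, which amounts
to infinitely many conditions. In the constructions of branched minimal
hypersurfaces known to us, a symmetry takes care of these conditions, and it
also dictates the branch set.

Our starting point is the work of Dipierro, Savin and Valdinoci \cite{DSV20} on
fractional equations, in which the same tension appears at the boundary of a
domain. Solutions of $(-\Delta)^\sigma u=0$ grow like the power $\sigma$ of the
distance, and it is shown in \cite{DSV20} that the coefficient of this power can
be chosen at will, up to a small error. On the other hand, where a nonlocal
minimal graph is continuous, this term is absent and the growth is of order
$1+\sigma$ (see \cite{DSV26} for all dimensions).

We use both sides of this picture. The flexibility of the linear equation lets
us make the forbidden coefficient \emph{small} along an arbitrary submanifold,
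with the next coefficient bounded away from zero. We then impose the
\emph{exact} vanishing required by the nonlinear problem, and pay for it with a
small displacement of the submanifold.

\subsection{Flexibility of the linear equation}

Throughout the paper $n\ge3$, and $\Sigma\subset\R^n$ is a nonempty smooth closed
(that is, compact and without boundary) submanifold of dimension $n-2$. It need
not be connected or orientable. We set $r(x):=\operatorname{dist}(x,\Sigma)$.

By Alexander duality, the meridians of the components of $\Sigma$ form a basis
of $H_1(\R^n\setminus\Sigma;\mathbb Z_2)$. Hence there is a unique double cover
$M$ of $\R^n\setminus\Sigma$ that is nontrivial along every meridian. A
\emph{section} is a real function on $M$ that is odd under the exchange of the
sheets. Even functions on $M$ are identified with functions on
$\R^n\setminus\Sigma$.

Fix $r_0>0$ small and let $T:=\{r<r_0\}$. In $\{r<2r_0\}$ we write
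\[
x=t+z_1\nu_1(t)+z_2\nu_2(t),\qquad t\in\Sigma,\quad z=z_1+iz_2,
\]
where $\nu_1,\nu_2$ is a local orthonormal normal frame. In these coordinates
\begin{equation}\label{LAP}
\Delta=4\partial_z\partial_{\bar z}+b_1(t)\partial_{z_1}+b_2(t)\partial_{z_2}+L,
\end{equation}
where $b_1\nu_1+b_2\nu_2$ is minus the mean curvature vector of $\Sigma$. The
operator $L$ has smooth coefficients and consists of terms of the types
$\partial_t^2$, $\partial_t$, $O(r)\partial_t\partial_{z_j}$,
$O(r)\partial_{z_j}$ and $O(r^2)\partial_{z_j}\partial_{z_l}$, so it does not
lower the homogeneity in $z$.

For $\mu\in\{\frac12,\frac32\}$, the sections of the form $\Re(cz^\mu)$ on the
normal disc at $t$ form a real plane, independent of the frame. These planes
form a smooth vector bundle $\cH^\mu$ over $\Sigma$. In a local frame, we
identify an element of $\cH^\mu$ with its coefficient $c\in\C$. Set
\[
\psi:=z^{1/2}\big(1-\tfrac14(b_1+ib_2)\bar z\big).
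\]
If $A$ and $B$ are smooth and take values in $\cH^{1/2}$ and $\cH^{3/2}$, then
$\Re(A\psi+Bz^{3/2})$ does not depend on the frame, and \eqref{LAP} gives
\begin{equation}\label{MOD}
\Delta\Re\big(A(t)\psi+B(t)z^{3/2}\big)=O(r^{1/2}).
\end{equation}
Every harmonic section $v$ with finite Dirichlet energy near $\Sigma$ has an
expansion
\begin{equation}\label{EXP}
v=\Re\big(A(t)\psi+B(t)z^{3/2}\big)+O(r^2),
\end{equation}
see Lemma~\ref{L:EXP}. Our first result says that $A$ and $B$ are essentially
unconstrained, even for entire solutions.

\begin{theorem}\label{T:FLEX}
Let $A_0$ and $B_0$ be smooth, with values in $\cH^{1/2}$ and $\cH^{3/2}$
respectively, and let $\eta>0$. Then there is a harmonic section $v$ on
$\R^n\setminus\Sigma$, with locally finite energy and polynomial growth, whose
coefficients in \eqref{EXP} satisfy
\[
\|A-A_0\|_{C^{1,1/2}(\Sigma)}+\|B-B_0\|_{C^{1/2}(\Sigma)}\le\eta.
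\]
\end{theorem}

The link with \cite{DSV20} is concrete. Suppose that $\Sigma$ bounds a domain
$D$ in a hyperplane. Take a function on the hyperplane that is
$\frac12$-harmonic in $D$ and zero outside $D$. Its harmonic extension
continues, by reflection, to a harmonic section, and $A$ is its fractional
normal derivative. Thus Theorem~\ref{T:FLEX} is a counterpart of
\cite[Theorem~1.1]{DSV20} with $\sigma=\frac12$, for curved edges that need not
lie in a hyperplane. The proof in \cite{DSV20}, like that in \cite{DSV17},
combines a duality argument for jets with a rescaling. Since we need the whole
of $\Sigma$ at once, we use instead the duality argument of Lax and Malgrange
\cite{Lax,Mal}.

\subsection{Branch sets of stable minimal hypersurfaces}

We now turn to the equation
\begin{equation}\label{MSE}
\mathsf a(\nabla u):D^2u=0,\qquad\text{where }\ \mathsf a(p):=(1+|p|^2)I-p\otimes p.
\end{equation}

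\begin{defn}
A \emph{two-valued minimal graph} over a ball is a two-valued function $u$ of
class $C^{1,1/2}$ that is locally a pair of smooth solutions of \eqref{MSE}
outside a closed set of finite $(n-2)$-dimensional measure. Its \emph{branch
set} consists of the points near which $u$ is not a pair of smooth functions.

If $u=\{v,-v\}$, we call the branch set \emph{nondegenerate} when it is a smooth
closed submanifold of codimension two, $v$ is a section for this submanifold,
and on the normal discs $v=\Re(B(t)z^{3/2})+o(r^{3/2})$, with $B$ continuous and
nowhere zero.
\end{defn}

The graph of such a function is a stationary varifold and a \emph{stable}
branched minimal immersion in $\R^{n+1}$. Indeed, the vertical component of the
upward normal is a positive Jacobi field, which gives stability away from the
branch set \cite{FCS}. The branch set has zero capacity, so it is removed by a
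cutoff argument.

These objects are the local models for stable minimal hypersurfaces near planes
of multiplicity two, by Wickramasekera \cite{Wic}. Their branch sets have
dimension at most $n-2$ by Simon and Wickramasekera \cite{SW16}, and are
rectifiable by Krummel and Wickramasekera \cite{KW}. Krummel \cite{Kru14} proved
that they are analytic where the frequency is constant.

Much less is known about existence. For $n=2$ one has the Weierstrass
representation, and simple interior branch points of minimal discs in $\R^3$ can
persist under perturbations of the boundary, see B\"ohme and Tromba \cite{BT}.
For $n\ge3$, Simon and Wickramasekera \cite{SW07} constructed examples branching
along the axis of a cylinder, from boundary data with a rotational symmetry; see
also \cite{Kru19}. Without the symmetry, the solution may be discontinuous on
the axis \cite{Ros}, much as a nonlocal minimal graph sticks to the wall of its
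domain. Franceschini, Mazzeo and Minter \cite{FMM} used reflection symmetries,
following Taubes and Wu \cite{TW}, to obtain stratified branch sets. To our
knowledge, these works leave open whether a branch set in Euclidean space can be
compact when $n\ge3$, and which topological types are possible.

Our main result answers this question. It involves the condition
\begin{equation}\label{TOP}
\text{the bundle $\cH^{3/2}$ has a nowhere vanishing continuous section.}
\end{equation}
For a normal vector field $h$ on $\Sigma$ we write
$\Sigma_h:=\{t+h(t):t\in\Sigma\}$.

\begin{theorem}\label{T:MAIN}
Let $\Sigma\subset B_R$ satisfy \eqref{TOP}; this is always the case if $\Sigma$
is orientable. Let $k\in\mathbb N$ and $\eta>0$. Then there are a smooth normal
field $h$ with $\|h\|_{C^k(\Sigma)}\le\eta$ and a stable two-valued minimal
graph $u=\{v,-v\}$ over $B_R$, with $|v|+|\nabla v|\le\eta$, whose branch set is
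exactly $\Sigma_h$ and is nondegenerate.

Conversely, if $\Sigma$ is isotopic to a nondegenerate branch set, then
\eqref{TOP} holds.
\end{theorem}

Thus every link in $\R^3$ is, up to isotopy, the branch set of a stable
two-valued minimal graph in $\R^4$. Condition \eqref{TOP} can fail. The three
nodal rays of $\Re(Bz^{3/2})$ give a three-valued unit normal field, so a closed
surface in $\R^4$ that satisfies \eqref{TOP} has normal Euler number zero. This
excludes the projective plane, whose normal Euler number is $\pm2$ \cite{Mas}.

The symmetry $u=\{v,-v\}$ is not what causes the branching, which occurs for an
\emph{open} set of boundary values.

\begin{theorem}\label{T:OPEN}
The graph in Theorem~\ref{T:MAIN} can be chosen with smooth boundary values
$\{g,-g\}$ on $\partial B_R$ and with the following property. There is
$\delta>0$ such that, whenever
\[
\|g_1-g\|_{C^{2,1/2}(\partial B_R)}+\|g_2+g\|_{C^{2,1/2}(\partial B_R)}\le\delta,
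\]
some stable two-valued minimal graph over $B_R$ has boundary values
$\{g_1,g_2\}$ and branch set $\Sigma_{h'}$, with
$\|h'\|_{C^{1,1/2}(\Sigma)}\le\eta$.
\end{theorem}

For the Laplace equation the construction is global.

\begin{theorem}\label{T:HARM}
Let $\Sigma$ satisfy \eqref{TOP}, and let $k\in\mathbb N$ and $\eta>0$. Then
there are a smooth normal field $h$ with $\|h\|_{C^k(\Sigma)}\le\eta$ and a
harmonic section on $\R^n\setminus\Sigma_h$, with polynomial growth, whose
coefficient $A$ vanishes identically and whose coefficient $B$ vanishes nowhere.
\end{theorem}

Such sections are the nondegenerate $\mathbb Z/2$ harmonic functions of gauge
theory. Yan \cite{Yan} found explicit ones on $\R^n$ branching along ellipsoids,
and other examples are in \cite{TW,HMT}. Their deformation theory on closed
manifolds is due to Donaldson \cite{Don}. From that work we take the observation
that a displacement $h$ of the branch set changes $A$ by a multiple of $Bh$.
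Donaldson uses the Nash--Moser theorem. We work instead in H\"older spaces in
which no derivative is lost, and this lets us handle \eqref{MSE} by a
contraction. The general plan of a local model, a global approximation and a
stability theorem is that of Enciso and Peralta-Salas \cite{EP} for level sets.
The way we recover smoothness from a parameter goes back to Angenent \cite{Ang}.

Two natural questions are not covered by our method.

\begin{open}[Exact prescription]
Which real analytic submanifolds are branch sets of two-valued minimal graphs
over a ball, with no perturbation at all?
\end{open}

\begin{open}[Higher order branching]
Which submanifolds occur when the leading term is $\Re z^{5/2}$, or when there
are more than two sheets? In these cases several coefficients must vanish, and a
displacement of $\Sigma$ corrects only one of them.
\end{open}

\subsection{Organization of the paper}
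Section~\ref{S:FLEX} establishes the expansion \eqref{EXP} and proves
Theorem~\ref{T:FLEX}. In Section~\ref{S:CV} we construct the changes of
variables that move $\Sigma$, and we invert the linearized problem.
Theorems~\ref{T:MAIN}, \ref{T:OPEN} and~\ref{T:HARM} are proved together in
Section~\ref{S:MAIN}. Appendix~\ref{S:APP} treats harmonic sections around a
flat edge.

\section{Proof of Theorem~\ref{T:FLEX}}\label{S:FLEX}

We start with some standard facts. Since $\Sigma$ has zero capacity, the
sections vanishing near $\Sigma$ are dense among those of finite energy. Hence,
if $\phi$ has finite energy and $\Delta\phi=f$ away from $\Sigma$, the equation
holds weakly against all compactly supported sections of finite energy. Also,
Kato's inequality $\Delta|\phi|\ge-|f|$ holds across $\Sigma$, so $\phi$ obeys
the usual local bounds in $L^\infty$.

Apply the Sobolev inequality to $|\phi|$ and use the Lax--Milgram theorem. For
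every compactly supported section $f\in L^2$ we obtain a unique solution
$\phi=G_\infty f$ of $\Delta\phi=f$ with $\nabla\phi\in L^2(\R^n)$ and
$\phi\in L^{2n/(n-2)}(\R^n)$. Similarly, $G_Rf$ denotes the solution of finite
energy in $B_R$ that vanishes on $\partial B_R$. We always assume that
$\{r\le2r_0\}\subset B_R$.

Expansions like the next one are known for smoother data, see \cite{Don}. We
need the sharp regularity of the coefficients when the right hand side is only
bounded.

\begin{lemma}\label{L:EXP}
Let $\phi$ be a section of finite energy in $\{r<2r_0\}$, with $\Delta\phi=f$
bounded. Let $K:=\|\phi\|_{L^2}+\|f\|_{L^\infty}$. Then there are unique
$A=A(\phi)$ and $B=B(\phi)$, depending linearly on $\phi$, such that
\begin{gather*}
\|A\|_{C^{1,1/2}(\Sigma)}+\|B\|_{C^{1/2}(\Sigma)}\le CK,\\
\big|\phi-\Re\big(A(t)\psi+B(t)z^{3/2}\big)\big|\le CKr^2\quad\text{in }T.
\end{gather*}
\end{lemma}

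\begin{proof}
Fix $p\in\Sigma$, a local frame, and normal coordinates $\tau\in\R^{n-2}$ on
$\Sigma$ centered at $p$. Let $Q_\varrho:=\{|\tau|^2+|z|^2<\varrho^2\}$, and let
$m_\varrho$ denote the quadratic mean over $Q_\varrho$. In the coordinates
$(\tau,z)$, the metric of $\R^n$ is $I+O(\varrho)$ on $Q_\varrho$.

A \emph{model} is a section
\[
P=\Re\big((c_0+c'\cdot\tau)\psi+c_1z^{3/2}\big),\qquad
\|P\|:=|c_0|+|c'|+|c_1|.
\]
By \eqref{MOD}, $|\Delta P|\le C\|P\|$. A \emph{flat model} is the same
expression with $z^{1/2}$ in place of $\psi$.

There are $\vartheta,\delta\in(0,\frac14)$ and $C_1>0$ with the following
property. Suppose that $\tilde\phi$ has finite energy in $Q_1$ and
$m_1(\tilde\phi)\le1$. Suppose also that $|\Delta_g\tilde\phi|\le2\delta$ for a
metric with $|g-I|\le\delta$. Then some flat model $P^0$ satisfies
\begin{equation}\label{STEP}
\|P^0\|\le C_1,\qquad m_\vartheta(\tilde\phi-P^0)\le\vartheta^2/2.
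\end{equation}
Indeed, for $\delta=0$ and small $\vartheta$, Lemma~\ref{L:FLAT} gives this with
$\vartheta^2/4$. The case of small $\delta$ follows by contradiction, using the
Caccioppoli inequality and Rellich's theorem.

Let $\varrho_0$ be small, $\varrho_j:=\vartheta^j\varrho_0$, and
$K_0:=\|f\|_{L^\infty}/\delta+\varrho_0^{-2}m_{\varrho_0}(\phi)$. We construct
models $P_j$, with $P_0=0$, such that
\begin{equation}\label{IND}
m_{\varrho_j}(\phi-P_j)\le K_0\varrho_j^2.
\end{equation}
Moreover, the coefficients $c_0,c',c_1$ of $P_{j+1}-P_j$ will be bounded by
$C_1K_0$ times $\varrho_j^{3/2},\varrho_j^{1/2},\varrho_j^{1/2}$ respectively.

Suppose that $P_0,\dots,P_j$ have been found. Then
$\|P_j\|\le CK_0\varrho_0^{1/2}$, and so $|\Delta(\phi-P_j)|\le2\delta K_0$ if
$\varrho_0$ is small. We apply \eqref{STEP} to
$\tilde\phi:=(\phi-P_j)(\varrho_j\,\cdot)/(K_0\varrho_j^2)$. We then scale $P^0$
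back, replace $z^{1/2}$ by $\psi$, and add the result to $P_j$. The replacement
changes $P^0$ by $O(\varrho_j)$, which is less than $\vartheta^2/2$. This gives
\eqref{IND} for $j+1$.

The models $P_j$ converge to a model $P_p$ with $\|P_p\|\le CK$ and
$m_\varrho(\phi-P_p)\le CK\varrho^2$. By the local bound in $L^\infty$,
\begin{equation}\label{PT}
|\phi(x)-P_p(x)|\le CK|x-p|^2\qquad\text{near }p.
\end{equation}
Define $A(p)$ and $B(p)$ as the coefficients $c_0$ and $c_1$ of $P_p$. Then
\eqref{PT}, restricted to the normal disc at $p$, gives the expansion.
Uniqueness and linearity are clear.

Now let $p'\in\Sigma$ be at a small distance $d$ from $p$, and use the same frame
at both points. On $B_d(p')$ we have $P_p-P_{p'}=O(Kd^2)$, and $P_p$ differs by
$O(Kd^{5/2})$ from a model centered at $p'$. All norms on the space of flat
models are equivalent, so after rescaling by $d$ we find
\[
|A(p')-A(p)-c'(p)\cdot\tau(p')|\le CKd^{3/2},\qquad
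|B(p')-B(p)|\le CKd^{1/2}.
\]
These are the required H\"older bounds.
\end{proof}

Next we solve the equation to infinite order along $\Sigma$, with prescribed
leading coefficients. As in \cite{DSV20}, the point is that a non-integer
exponent excludes resonances.

\begin{lemma}\label{L:FORMAL}
Let $A_0$ and $B_0$ be smooth. Then there is a section $v_0$, compactly
supported in $T$ and smooth away from $\Sigma$, such that, for all $j$ and $l$,
\[
D^j\big(v_0-\Re(A_0\psi+B_0z^{3/2})\big)=O(r^{5/2-j}),\qquad
D^j\Delta v_0=O(r^l).
\]
\end{lemma}

\begin{proof}
By a \emph{term of degree $d$} we mean a section that is locally a finite sum of
expressions $\Re(c(t)z^{j+1/2}\bar z^l)$, where $c$ is smooth, $j\in\mathbb Z$,
$l\in\{0,1,\dots\}$ and $j+l+\frac12=d$. By \eqref{LAP} and Taylor's formula,
$\Delta-4\partial_z\partial_{\bar z}$ maps a term of degree $d$ to an asymptotic
sum of terms of degree at least $d-1$. Moreover,
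\[
\partial_z\partial_{\bar z}\big(z^{j+3/2}\bar z^{l+1}\big)
=(j+\tfrac32)(l+1)\,z^{j+1/2}\bar z^l,
\]
and the numerical factor is never zero. Using a partition of unity on $\Sigma$,
we see that every term of degree $d$ is the image under
$4\partial_z\partial_{\bar z}$ of a term of degree $d+2$.

By \eqref{MOD}, the Laplacian of $\Re(A_0\psi+B_0z^{3/2})$ contains only terms
of degree at least $\frac12$. We remove them one degree at a time by adding
terms of degree $\frac52,\frac72,\dots$. We then sum the series by Borel's lemma
in the variable $r$, and multiply by a cutoff.
\end{proof}

The following lemma passes from local solutions to entire ones.

\begin{lemma}\label{L:RUNGE}
Let $\rho>0$ be small, and let $\phi$ be a harmonic section of finite energy in
$\{r<4\rho\}$. Then $\phi$ is a limit in $L^2(\{r<3\rho\})$ of harmonic sections
on $\R^n\setminus\Sigma$ with locally finite energy and polynomial growth.
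\end{lemma}

\begin{proof}
Since $n\ge3$, the cover $M$ is trivial outside $B_R$, and there we regard
sections as functions. Let $\chi$ be smooth, equal to $0$ near $\overline{B_R}$
and to $1$ outside $B_{2R}$. For every harmonic polynomial $P$, the section
\[
u_P:=\chi P-G_\infty\big(\Delta(\chi P)\big)
\]
is harmonic, with locally finite energy and polynomial growth.

Let $f\in L^2$ be a section supported in $\{r\le3\rho\}$ and orthogonal to all
the $u_P$. It suffices to show that $f$ is orthogonal to $\phi$. Set
$\omega:=G_\infty f$. The symmetry of $G_\infty$ and Green's formula give
\[
0=-\int fu_P=\int\omega\,\Delta(\chi P)
=\int_{\partial B_{3R}}(\omega\,\partial_\nu P-P\,\partial_\nu\omega).
\]
Outside $B_R$ the function $\omega$ is harmonic and decays at infinity. The last
identity says that all the coefficients of its expansion in spherical harmonics
vanish. Hence $\omega=0$ outside $B_R$.

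Since $\Sigma$ has codimension two, the set $\{r>3\rho\}$ is connected. By
analyticity, $\omega=0$ on this set. Finally, let $\chi_1$ be a cutoff supported
in $\{r<4\rho\}$ and equal to $1$ near $\{r\le3\rho\}$. Then
\[
\int f\phi=\int f\chi_1\phi=\int\omega\,\Delta(\chi_1\phi)=0.\qedhere
\]
\end{proof}

We record the flexibility in the form needed for the nonlinear problem. The
$C^m$ norm of a section means the supremum, away from $\Sigma$, of its
derivatives of order at most $m$.

\begin{lemma}\label{L:V}
Let $v_0$ be as in Lemma~\ref{L:FORMAL}, and let $f_0:=\Delta v_0$. For every
small $\rho>0$ there is a smooth section $V=V_\rho$ with polynomial growth,
vanishing in $\{r<\rho\}$, such that $F:=-\Delta V$ is compactly supported in
$T$ and
\begin{equation}\label{FF}
\|F-f_0\|_{C^m}\le C_m\rho^3\qquad\text{for all }m\le1/\rho.
\end{equation}
The constants $C_m$ do not depend on $\rho$.
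\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Set $f^\rho:=(1-\chi(r/4\rho))f_0$. Since $f_0$ vanishes to
infinite order on $\Sigma$, we have $\|f^\rho-f_0\|_{C^m}\le C_m\rho^3$.

The section $\phi:=G_\infty f^\rho$ is harmonic in $\{r<4\rho\}$. Let $v_*$ be
an entire approximation of it given by Lemma~\ref{L:RUNGE}, and set
\[
V:=\big(1-\chi(r/\rho)\big)(v_*-\phi).
\]
Then
\[
F=f^\rho+\Delta\big(\chi(r/\rho)(v_*-\phi)\big).
\]
The last term is supported in $\{\rho\le r\le2\rho\}$. By interior estimates,
its $C^m$ norms with $m\le1/\rho$ are less than $\rho^3$ once $v_*$ is close
enough to $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:FLEX}]
The section $v:=V+G_\infty F$ is harmonic. Since $v_0=G_\infty f_0$, near
$\Sigma$ we have $v=v_0+G_\infty(F-f_0)$. By Lemma~\ref{L:EXP} and \eqref{FF},
the coefficients of $v$ differ from $A_0$ and $B_0$ by at most $C\rho^3$ in the
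stated norms.
\end{proof}

We have no control on the size of $V$ as $\rho\to0$. This will do no harm,
because the linear problem only sees $F$.

\section{Useful changes of variables}\label{S:CV}

For a function $f$ on $M$ and $\mu\in\R$, we set
\[
\|f\|_\mu:=\sup_{x\in B_R\setminus\Sigma}\Big(r(x)^{-\mu}|f(x)|
+r(x)^{\frac12-\mu}[f]_{C^{1/2}(B_{r(x)/2}(x)\cap B_R)}\Big),
\]
where the supremum also runs over the two sheets. We say that $f$ has
\emph{weight $\mu$} if this norm is finite. Weights add under products. A
function in $C^{1/2}(\overline{B_R})$ has weight $0$, and it has weight
$\frac12$ if it vanishes on $\Sigma$.

We treat two cases at once.
\begin{itemize}
\item In the \emph{Dirichlet case}, $G:=G_R$ and $Y$ is the space of sections of
weight $0$ on $B_R$.
\item In the \emph{entire case}, $G:=G_\infty$ and $Y$ is the space of sections
of weight $0$ that vanish outside $T$.
\end{itemize}
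In both cases we define
\[
\cW:=\{w=Gf:\ f\in Y,\ A(w)=0\},\qquad\|w\|_{\cW}:=\|\Delta w\|_0.
\]
By Lemma~\ref{L:EXP}, this is a Banach space. The constraint $A(w)=0$ is the one
imposed by bounded slope, and on $\cW$ the nonlinear operator will make sense.

The \emph{normal block} of a matrix field at $t\in\Sigma$ is its restriction, as
a bilinear form, to the normal plane $N_t\Sigma$.

\begin{lemma}\label{L:W}
Let $w\in\cW$. Then
\begin{equation}\label{W1}
\|\nabla w\|_{1/2}+\|D^2w\|_{-1/2}\le C\|w\|_{\cW}.
\end{equation}
If $S\in C^{1/2}(\overline{B_R})$ is a symmetric matrix field whose normal block
vanishes on $\Sigma$, then
\begin{equation}\label{W2}
\|S:D^2w\|_0\le C\|S\|_{C^{1/2}}\|w\|_{\cW}.
\end{equation}
\end{lemma}

\begin{proof}
Assume that $\|w\|_{\cW}=1$. Away from $\Sigma$ the bounds follow from the
Schauder estimates, up to $\partial B_R$ in the Dirichlet case.

Let $x$ be close to $\Sigma$, and let $p$ be its projection on $\Sigma$. By
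Lemma~\ref{L:EXP}, the section $w_1:=w-\Re(B(p)z^{3/2})$ is $O(r(x)^2)$ in
$B_{3r(x)/4}(x)$. Its Laplacian is bounded there in the scaled H\"older norm. By
the Schauder estimates, $D^2w_1$ and $\nabla w_1/r(x)$ are bounded in the scaled
H\"older norm on $B_{r(x)/2}(x)$. This gives \eqref{W1}.

Let $\Pi$ be a smooth symmetric matrix field which, on $\Sigma$, is the
orthogonal projection onto the tangent space. Then $\Pi\nabla z=O(r)$, and
\[
D^2z^{3/2}=\tfrac34z^{-1/2}\nabla z\otimes\nabla z+\tfrac32z^{1/2}D^2z.
\]
Together with the bound on $w_1$, this shows that $\|\Pi D^2w\|_0\le C$.

Finally, $(I-\Pi)S(I-\Pi)$ vanishes on $\Sigma$, so it has weight $\frac12$ and
we can apply \eqref{W1} to it. Each of the remaining parts of $S$ has a factor
$\Pi$ on one side. This proves \eqref{W2}.
\end{proof}

Let $\cX$ be the space of vector fields $X$ on $\R^n$ that vanish outside $T$
and satisfy
\[
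\|X\|_{\cX}:=\|X\|_{C^{1,1/2}}+\|D^2X\|_{-1/2}<\infty.
\]
If $X$ is small, $\Phi:=\id+X$ is a diffeomorphism. We pull back derivatives by
setting $\nabla_\Phi f:=(\nabla(f\circ\Phi^{-1}))\circ\Phi$, and likewise for
$D^2_\Phi$ and $\Delta_\Phi$. The chain rule gives
\begin{equation}\label{CHAIN}
\nabla_\Phi f=D\Phi^{-T}\nabla f,\qquad
D^2_\Phi f=D\Phi^{-T}\Big(D^2f-\sum_j(\nabla_\Phi f)_jD^2X^j\Big)D\Phi^{-1}.
\end{equation}

We call $\Phi$ \emph{adapted} if the normal block of $(D\Phi^TD\Phi)^{-1}$ is
the identity on $\Sigma$. Equivalently, $D\Phi^{-T}$ maps the normal planes of
$\Sigma$ isometrically onto those of $\Phi(\Sigma)$. By \eqref{CHAIN} and
Lemma~\ref{L:W},
\begin{equation}\label{ADAPT}
\|\Delta_\Phi w-\Delta w\|_0\le C\|X\|_{\cX}\|w\|_{\cW}
\qquad\text{if $\Phi$ is adapted.}
\end{equation}

The next lemma provides adapted maps that move $\Sigma$ in a prescribed way. The
extra function $q$ will be the average of the two sheets. It is needed only for
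Theorem~\ref{T:OPEN}.

\begin{lemma}\label{L:X}
There is a map $(h,q)\mapsto X(h,q)\in\cX$, defined for small normal fields
$h\in C^{1,1/2}(\Sigma)$ and small functions $q\in C^{1,1/2}(\overline{B_R})$,
with the following properties. It is smooth, with bounded derivatives of every
order, and $X(0,0)=0$. On $\Sigma$ we have $X(h,q)=h$, and, for
$\Phi=\id+X(h,q)$,
\begin{equation}\label{BLOCK}
\text{the normal block of }\big(D\Phi^TD\Phi+\nabla q\otimes\nabla q\big)^{-1}
\text{ is the identity.}
\end{equation}
\end{lemma}

\begin{proof}
At $t\in\Sigma$, let $J$ be the linear map that equals $dh(t)$ on $T_t\Sigma$ and
equals a symmetric map $E:N_t\Sigma\to N_t\Sigma$ on $N_t\Sigma$. With $I+J$ in
place of $D\Phi$, condition \eqref{BLOCK} is an equation for $E$. When $dh(t)$
and $\nabla q(t)$ vanish, $E=0$ solves it, and the linearization in $E$ is
$E\mapsto-2E$. Hence the solution is a smooth function of $t$, $dh(t)$ and
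$\nabla q(t)$. In particular, $J\in C^{1/2}(\Sigma)$ depends smoothly on $(h,q)$.

The pair $(h,J)$ is a Whitney jet of class $C^{1,1/2}$ on $\Sigma$. Whitney's
extension operator is linear and bounded from such jets to $C^{1,1/2}(\R^n)$.
The extension is smooth away from $\Sigma$, and for $j\ge2$ its derivatives of
order $j$ are bounded by $Cr^{3/2-j}$ times the norm of the jet, see
\cite[Chapter~VI]{Ste}. We let $X(h,q)$ be the extension of $(h,J)$, multiplied
by a fixed cutoff that is supported in $T$ and equals $1$ near $\Sigma$.
\end{proof}

From now on we assume \eqref{TOP}. We fix a smooth and nowhere vanishing $B_0$,
and we let $v_0$ be given by Lemma~\ref{L:FORMAL} with $A_0=0$. Then $v_0\in\cW$
in both cases. We write $\dot X_h$ for the derivative of $X(\cdot,0)$ at zero in
the direction $h$.

\begin{lemma}\label{L:ISO}
The map
\[
\Lambda_0(h,w):=\Delta\big(w-\dot X_h\cdot\nabla v_0\big)
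\]
is an isomorphism from $C^{1,1/2}(\Sigma;N\Sigma)\times\cW$ onto $Y$.
\end{lemma}

\begin{proof}
Let $\Phi=\id+X(h,0)$. By \eqref{CHAIN} and Lemma~\ref{L:W}, the map
$h\mapsto\Delta_\Phi v_0$ is smooth with values in $Y$. Its derivative at zero is
\begin{equation}\label{DER}
-2D\dot X_h:D^2v_0-\Delta\dot X_h\cdot\nabla v_0
=-\Delta(\dot X_h\cdot\nabla v_0)+\dot X_h\cdot\nabla f_0.
\end{equation}
Hence $\Delta(\dot X_h\cdot\nabla v_0)\in Y$, and $\Lambda_0$ is bounded.

The section $\dot X_h\cdot\nabla v_0$ is supported in $\overline T$. It has
finite energy, since its gradient is $O(r^{-1/2})$. So it belongs to the range
of $G$. Write $h=h_1\nu_1+h_2\nu_2$. Since $\dot X_h=h(t)+O(r)$, we find
\[
A(\dot X_h\cdot\nabla v_0)=\tfrac32B_0\,(h_1+ih_2).
\]
As $B_0$ is smooth and nowhere zero, the right hand side defines a smooth bundle
isomorphism $N\Sigma\to\cH^{1/2}$.

Now $\Lambda_0(h,w)=f$ is equivalent to $w=Gf+\dot X_h\cdot\nabla v_0$. This
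section belongs to $\cW$ if and only if
\[
\tfrac32B_0\,(h_1+ih_2)=-A(Gf).
\]
By Lemma~\ref{L:EXP}, this equation has exactly one solution $h$, and
$\|h\|_{C^{1,1/2}}\le C\|f\|_0$.
\end{proof}

We also need the corresponding fact for even functions. Let $Y^+$ be the space
of even functions of weight $-\frac12$, and let
\[
\cQ:=\big\{q\in C^{1,1/2}(\overline{B_R}):\ \|D^2q\|_{-1/2}<\infty,\
q=0\text{ on }\partial B_R\big\}.
\]

\begin{lemma}\label{L:EVEN}
The Laplacian is an isomorphism from $\cQ$ onto $Y^+$.
\end{lemma}

\begin{proof}
If $f\in Y^+$, then
$\int_{B_\varrho(x)\cap B_R}|f|\le C\|f\|_{-1/2}\,\varrho^{n-1/2}$ for all $x$
and $\varrho$. By the standard estimate for the Newtonian potential, the
solution $q$ of the Dirichlet problem is of class $C^{1,1/2}$. The Schauder
estimates on $B_{3r(x)/4}(x)$, applied to $q$ minus its tangent affine function
at $x$, give the bound on $D^2q$. Uniqueness holds because $\Sigma$ has zero
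capacity.
\end{proof}

\section{Proof of Theorems~\ref{T:MAIN}, \ref{T:OPEN} and~\ref{T:HARM}}
\label{S:MAIN}

Let $V$ and $F$ be given by Lemma~\ref{L:V}, with $\rho$ small. Constants do not
depend on $\rho$ unless we say so. Let $\chi_0$ be a fixed cutoff, supported in
$T$ and equal to $1$ near $\Sigma$.

The unknown is
\[
\xi=(h,w,q)\in C^{1,1/2}(\Sigma;N\Sigma)\times\cW\times\cQ.
\]
It ranges in the closed ball $\mathcal B$ of radius $\rho^2$ centered at
$\xi_0:=(0,v_0,0)$. There are three parameters:
\begin{itemize}
\item the amplitude $\e\in[0,1]$;
\item a function $\beta$ on $M$, of class $C^{2,1/2}$ over $\overline{B_R}$ and
vanishing on $T$, which perturbs the boundary values;
\item a vector $e\in\R^n$ with $|e|\le\rho^3$, which is used only to prove
smoothness.
\end{itemize}
In the entire case we always take $\e=0$, $\beta=0$ and $q=0$, and we drop the
even components below. We set
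\begin{equation}\label{DEF}
\begin{gathered}
\Phi:=\id+X(h,\e q)-\chi_0e,\qquad U:=V\circ\Phi+\beta+w+q,\\
\cG(\xi;\e,\beta,e):=\mathsf a(\e\nabla_\Phi U):D^2_\Phi U.
\end{gathered}
\end{equation}
Here $|\Phi-\id|\le C\rho^2<\rho/4$. So $V\circ\Phi$ is a well defined section:
it is zero where $r\le\rho/2$, and elsewhere it is obtained by continuing $V$
along the segment from $x$ to $\Phi(x)$.

If $\cG=0$, then $\e\,U\circ\Phi^{-1}$ solves \eqref{MSE} away from
$\Phi(\Sigma)$. If moreover $\e=0$, then $U\circ\Phi^{-1}$ is harmonic there. We
regard $\cG$ as the pair formed by its odd part and its even part.

\begin{lemma}\label{L:G}
The map $\cG$ is smooth with values in $Y\times Y^+$. For fixed $\rho$, each of
its derivatives is bounded on bounded sets of parameters. When $\e=0$ and
$\beta=0$, the derivatives in $(\xi,e)$ of any fixed order are bounded
independently of $\rho$, for $\rho$ small.
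\end{lemma}

\begin{proof}
Let $P:=\nabla_\Phi q$ and $P':=\nabla_\Phi(U-q)$. Then $P\in C^{1/2}$, while
$P'$ has weight $\frac12$ and $D^2_\Phi U$ has weight $-\frac12$. We split
\begin{align*}
\cG={}&\mathsf a(\e P):D^2_\Phi w+\mathsf a(\e P):D^2_\Phi q
+\mathsf a(\e P):\big((D^2V)\circ\Phi+D^2\beta\big)\\
&+\big(\mathsf a(\e P+\e P')-\mathsf a(\e P)\big):D^2_\Phi U.
\end{align*}
The last two terms have weight $0$. The second is even and has weight
$-\frac12$. The first is odd, and we have to show that it has weight $0$.

In \eqref{CHAIN}, the products of $\nabla_\Phi w$ and $D^2\Phi$ have weight $0$.
For the remaining part we use that
$\mathsf a(p)=(1+|p|^2)(I+p\otimes p)^{-1}$ and $D\Phi^TP=\nabla q$. These give
\[
D\Phi^{-1}\mathsf a(\e P)D\Phi^{-T}=(1+\e^2|P|^2)(I+S),
\]
where
\[
S:=\big(D\Phi^TD\Phi+\e^2\nabla q\otimes\nabla q\big)^{-1}-I.
\]
By \eqref{BLOCK}, the normal block of $S$ vanishes on $\Sigma$. Hence
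$(I+S):D^2w=\Delta w+S:D^2w$ has weight $0$, by \eqref{W2}.

Every term is built from the map in Lemma~\ref{L:X} by bounded multilinear
operations, by inversion of matrices close to $I$ in the algebra $C^{1/2}$, and
by composition with derivatives of the smooth section $V$. This gives the
smoothness and the bounds for fixed $\rho$. Finally,
\begin{equation}\label{G0}
\cG(\xi;0,0,e)=\big(\Delta_\Phi w-F\circ\Phi,\ \Delta_\Phi q\big).
\end{equation}
This expression involves $V$ only through $F$, so the last claim follows from
\eqref{FF}.
\end{proof}

\begin{lemma}\label{L:FIX}
Let $m\in\mathbb N$ and let $\rho$ be small. If $\e$ and
$\|\beta\|_{C^{2,1/2}}$ are small enough, depending on $\rho$ and $m$, then
$\cG(\,\cdot\,;\e,\beta,e)$ has exactly one zero $\xi_e$ in $\mathcal B$.
Moreover,
\begin{equation}\label{CLOSE}
\|\xi_e-\xi_0\|\le C\rho^3,
\end{equation}
where at $e=0$ the zero $\xi_e$ is not to be confused with the center $\xi_0$ of
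$\mathcal B$. The zero depends smoothly on $e$, and its derivatives in $e$ of
order at most $m$ are bounded independently of $\rho$. If $\beta=0$, its
component $q$ vanishes.
\end{lemma}

\begin{proof}
Let $\Lambda(h,w,q):=(\Lambda_0(h,w),\Delta q)$. By Lemmas~\ref{L:ISO}
and~\ref{L:EVEN}, this is an isomorphism onto $Y\times Y^+$, and it does not
depend on $\rho$. From \eqref{G0} and \eqref{DER},
\begin{align*}
\cG(\xi_0;0,0,0)&=(f_0-F,\,0),\\
D_\xi\cG(\xi_0;0,0,0)(h,w,q)&=\Lambda(h,w,q)
+\big(\dot X_h\cdot\nabla(f_0-F),\,0\big).
\end{align*}
Therefore, by \eqref{FF} and Lemma~\ref{L:G},
\[
\|\cG(\xi_0;0,0,e)\|\le C\rho^3,\qquad
\|D_\xi\cG(\xi;0,0,e)-\Lambda\|\le C\rho^2\quad\text{for }\xi\in\mathcal B.
\]
Once $\rho$ is fixed, the same bounds hold with $2C$ for small $\e$ and $\beta$,
again by Lemma~\ref{L:G}.

Hence $\xi\mapsto\xi-\Lambda^{-1}\cG$ is a contraction of $\mathcal B$, and its
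fixed point satisfies \eqref{CLOSE}. The implicit function theorem gives the
smooth dependence on $e$. The bounds on the derivatives follow by
differentiating the equation, because the derivatives of $\cG$ in $(\xi,e)$ up
to order $m$ are bounded independently of $\rho$ when $\e$ and $\beta$ are small
enough. If $\beta=0$, the contraction preserves the condition $q=0$.
\end{proof}

From now on, $(h,w,q)$ denotes the zero given by Lemma~\ref{L:FIX} for $e=0$,
and $\Phi$ and $U$ are the corresponding objects in \eqref{DEF}. We write $h_e$
for the first component of the zero with parameter $e$. So far $h$ is only of
class $C^{1,1/2}$. The invariance of the equation under changes of variables
improves this.

\begin{lemma}\label{L:SMOOTH}
Let $\beta=0$. Then $h$ is smooth, and $\|h\|_{C^m(\Sigma)}\le C_m$.
\end{lemma}

\begin{proof}
Let $|e|\le\rho^3$. By \eqref{CLOSE}, the translate $\Sigma_h+e$ equals
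$\Sigma_{\tilde h}$ for some $\tilde h$ with
$\|\tilde h\|_{C^{1,1/2}}\le C\rho^3$. We claim that
\begin{equation}\label{TRANS}
\tilde h=h_e.
\end{equation}

Set
\[
\tilde\Phi:=\id+X(\tilde h,0)-\chi_0e,\qquad
\Psi:=\Phi^{-1}\circ\tilde\Phi,\qquad \tilde w:=w\circ\Psi.
\]
Both $\Phi$ and $\tilde\Phi$ are adapted and map $\Sigma$ onto $\Sigma_h$. Hence
$\Psi$ preserves $\Sigma$, and $\Psi^{-1}$ is adapted. By the chain rule,
$\|\Psi^{\pm1}-\id\|_{\cX}\le C\rho^3$. We use the lift of $\Psi$ to $M$ that is
the identity outside $T$.

We have $\Delta\tilde w=(\Delta_{\Psi^{-1}}w)\circ\Psi$, and composition with
$\Psi$ is bounded on $Y$. So \eqref{ADAPT} and \eqref{CLOSE} give
\[
\|\Delta\tilde w-f_0\circ\Psi\|_0\le C\rho^3.
\]
Also $\|f_0\circ\Psi-f_0\|_0\le C\rho^3$. Where $r$ is at most a large multiple
of $\rho^3$, this holds because $f_0$ vanishes to infinite order on $\Sigma$.
Elsewhere it follows from the mean value theorem.

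The section $\tilde w$ has finite energy, is $O(r^{3/2})$, and equals $w$
outside $T$. Thus $\tilde w\in\cW$ and $\|\tilde w-v_0\|_{\cW}\le C\rho^3$.
Consequently $(\tilde h,\tilde w,0)\in\mathcal B$. Since
$\tilde w\circ\tilde\Phi^{-1}=w\circ\Phi^{-1}$, this point describes the same
two-valued function as $(h,w,0)$. It is therefore a zero of $\cG$ with parameter
$e$, and the uniqueness in Lemma~\ref{L:FIX} proves \eqref{TRANS}.

Now fix $t\in\Sigma$. By \eqref{TRANS},
\[
t-e+h_e(t)\in\Sigma_h\qquad\text{for all small }e\in T_t\Sigma.
\]
As $h_e(t)\in N_t\Sigma$, this says that, near $t+h(t)$, the $C^1$ manifold
$\Sigma_h$ is the graph over $t+T_t\Sigma$ of the function
$e\mapsto h_{-e}(t)$. By Lemma~\ref{L:FIX}, this function is smooth, and its
derivatives up to order $m$ are bounded independently of $t$ and $\rho$. The
claim follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:MAIN} and~\ref{T:OPEN}]
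We work in the Dirichlet case. Take $m:=k+2$, then $\rho$ small, and then $\e>0$
and $\beta$ small. Define
\[
u:=\e\,U\circ\Phi^{-1}.
\]
Away from $\Sigma_h$, this is locally a pair of $C^{2,1/2}$ solutions of
\eqref{MSE}, which are therefore smooth. By \eqref{W1}, $u$ extends across
$\Sigma_h$ as a two-valued function of class $C^{1,1/2}$. So it is a two-valued
minimal graph, and it is stable, as explained in the introduction.

Near $\Sigma_h$, the difference of the two sheets is $\pm2\e\,w\circ\Phi^{-1}$.
By Lemma~\ref{L:EXP} and \eqref{CLOSE},
\begin{equation}\label{WB}
w=\Re\big(B(t)z^{3/2}\big)+O(r^2),\qquad\|B-B_0\|_{C^{1/2}}\le C\rho^3.
\end{equation}
In particular, $B$ vanishes nowhere. At each point of $\Sigma_h$, the difference
of the sheets therefore vanishes to order exactly $\frac32$. This is impossible
for the difference of two smooth functions. Hence the branch set of $u$ is
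exactly $\Sigma_h$.

Let first $\beta=0$. Then $q=0$, and $u=\{v,-v\}$. By Lemma~\ref{L:SMOOTH},
\eqref{CLOSE} and interpolation, $h$ is smooth and $\|h\|_{C^k}\le\eta$ when
$\rho$ is small. Taking $\e$ small then gives $|v|+|\nabla v|\le\eta$.

To check nondegeneracy, let $p\in\Sigma$ and let $y$ be a small vector normal to
$\Sigma_h$ at $\Phi(p)$. The map $\Phi$ is adapted and of class $C^{1,1/2}$.
Hence the point $\Phi^{-1}(\Phi(p)+y)$ has coordinates $t=p+O(|y|)$ and
$z=O_py+O(|y|^{3/2})$, where $O_p$ is an isometry depending continuously on $p$.
By \eqref{WB},
\[
v(\Phi(p)+y)=\e\Re\big(B(p)(O_py)^{3/2}\big)+O(|y|^2).
\]
This proves the existence statement in Theorem~\ref{T:MAIN}.

For general $\beta$, the boundary values of $u$ are $\e(V+\beta)$. The cover $M$
is trivial over $\partial B_R$, and any pair of functions in
$C^{2,1/2}(\partial B_R)$ is the trace of an admissible $\beta$ of comparable
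norm. Since $\|h\|_{C^{1,1/2}}\le C\rho^3$ by \eqref{CLOSE}, we obtain
Theorem~\ref{T:OPEN}, with $g:=\e V|_{\partial B_R}$.

It remains to prove the two topological statements in Theorem~\ref{T:MAIN}.
Suppose that $\Sigma$ is orientable. Then it is the transverse zero set of a
section of a complex line bundle over $\R^n$, and every such bundle is trivial.
So $\Sigma=\zeta^{-1}(0)$ for a smooth $\zeta:\R^n\to\C$ that has $0$ as a
regular value, and $M$ is the cover on which $\zeta^{1/2}$ is defined. The polar
decomposition deforms $d\zeta$, on the normal planes, into a family of
isometries. This gives a global orthonormal frame for which $z^{1/2}$ is defined
on $M$ near $\Sigma$. Then $\Re z^{3/2}$ verifies \eqref{TOP}.

Conversely, the coefficient $B$ of a nondegenerate branch set verifies
\eqref{TOP} for that set. Along an isotopy, the bundles $\cH^{3/2}$ form a
bundle over $\Sigma\times[0,1]$. Hence \eqref{TOP} is invariant under isotopy.
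\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:HARM}]
We use Lemma~\ref{L:FIX} in the entire case. The section
$U\circ\Phi^{-1}=V+w\circ\Phi^{-1}$ is harmonic on $\R^n\setminus\Sigma_h$. It
has polynomial growth, because $V$ does and $w$ decays at infinity. The
smoothness and smallness of $h$, and the expansion along $\Sigma_h$, follow from
Lemma~\ref{L:SMOOTH} and \eqref{WB} as in the previous proof.
\end{proof}

\appendix

\section{Harmonic sections around a flat edge}\label{S:APP}

Here the edge is $\R^{n-2}\times\{0\}$, with coordinates
$(\tau,z)\in\R^{n-2}\times\C$, and we use the notation in the proof of
Lemma~\ref{L:EXP}. The following fact is well known, and we include the argument
for completeness.

\begin{lemma}\label{L:FLAT}
Let $\phi\in L^2(Q_1)$ be a harmonic section with locally finite energy. Then
there is a flat model $P^0$ such that
\[
\|P^0\|\le C\,m_1(\phi),\qquad
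m_\vartheta(\phi-P^0)\le\vartheta^{5/2}m_1(\phi)\quad
\text{for all }\vartheta\in(0,1).
\]
\end{lemma}

\begin{proof}
On sections of finite energy over the unit sphere, the Laplacian has compact
resolvent. It has no kernel, since there are no nonzero constant sections. By
separation of variables, $\phi$ is a sum of homogeneous harmonic sections of
finite energy and positive degree. These are orthogonal on every ball centered
at the origin.

Let $H$ be one of them, of degree $d$. By difference quotients and the
Caccioppoli inequality, $\partial_{\tau_j}H$ is again harmonic with locally
finite energy. It has degree $d-1$, so it vanishes if $d\le1$. Hence some
nonzero derivative of $H$ in $\tau$, possibly of order zero, does not depend on
$\tau$. Such a section has the form $\Re(cz^{l+1/2})$ with
$l\in\{0,1,\dots\}$. Therefore $d\in\{\frac12,\frac32,\frac52,\dots\}$.

If $d=\frac12$, then $H=\Re(c_0z^{1/2})$. If $d=\frac32$, then
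$\partial_{\tau_j}H=\Re(c_j'z^{1/2})$, and so
$H=\Re(c'\cdot\tau\,z^{1/2}+c_1z^{3/2})$. We let $P^0$ be the sum of the
components of $\phi$ with these two degrees. Both estimates follow from
orthogonality.
\end{proof}

\end{document}
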